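# Critical collapse for the Einstein–scalar field system with a steep exponential potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the threshold of gravitational collapse for the spherically symmetric Einstein–scalar field system in $3+1$ dimensions with a steep negative exponential potential. In an open set of asymptotically flat data, we prove that the threshold is a Lipschitz hypersurface. Data on one side disperse, and data on the other side form trapped surfaces. Data on the hypersurface form naked singularities, all asymptotic to one smooth self-similar solution. The largest central curvature visible from infinity obeys a power law with a universal exponent. The proof rests on a spectral analysis and a comparison principle in the limit of weak coupling.

## 1. Introduction

### 1.1. The Einstein–scalar field system

We consider the equations
$$\mathrm{Ric}(g)=2\,d\varphi\otimes d\varphi+2V(\varphi)g,\qquad \Box_g\varphi=V'(\varphi),\qquad V(\varphi)=-\chi(\varphi)e^{p\varphi},\tag{1.1}$$
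for a Lorentzian metric $g$ in $3+1$ dimensions and a real scalar field $\varphi$. Here $\chi:\mathbb R\to[0,1]$ is a fixed smooth function, equal to $0$ near $-\infty$ and to $1$ near $+\infty$. Such potentials, with $p$ large, are familiar from ekpyrotic cosmology [18]. The cutoff makes Minkowski space a solution. Where $\chi=1$, the system is invariant under
$$(g,\varphi)\mapsto(\mu^2g,\ \varphi-\tfrac2p\log\mu),\qquad\mu>0.$$
Mass scales like length, so the problem is energy supercritical.

A self-similar solution of a supercritical equation can be read in two directions. Towards its vertex it describes a singularity. Away from its vertex it describes a large global solution, and the stability of such solutions is the subject of Sanwal, Schörkhuber and Wallauch [21]. The two readings meet at the threshold of singularity formation. In the picture found numerically by Choptuik [5], the threshold is the stable manifold of a self-similar solution. A solution just below it contracts self-similarly to a small scale and then expands again through all larger scales. Our aim is to prove this picture for (1.1).

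We work in spherical symmetry, with area radius $r$ and Hawking mass $m$. Data are posed on the future light cone of a point of the centre, where the function $\partial_r(r\varphi)$ can be prescribed freely. We take it in $\varphi_\infty+\mathcal Y$, where $V$ vanishes near $\varphi_\infty$ and
$$\mathcal Y=\Big\{f\in C^1([0,\infty)):\ \|f\|_{\mathcal Y}:=\sup_r\big(\langle r\rangle^2|f|+\langle r\rangle^3|f'|\big)<\infty\Big\}.$$
Such data are asymptotically flat.

Normalise the ingoing radial null geodesics by $\dot r=-1$ on the initial cone. As in [10], null infinity is *complete* if their affine length tends to infinity with the starting radius. We call it *incomplete* if this length stays bounded.

**Definition 1.1.** A maximal development

- *disperses* if it has no trapped sphere, its centre and null infinity are complete, and $\varphi\to\varphi_\infty$, $m/r\to0$ uniformly as advanced time tends to infinity;
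- *forms a naked singularity* if it has no trapped sphere, every outgoing cone reaches $r=\infty$, $V(\varphi)$ blows up at the centre in finite proper time, and null infinity is incomplete;
- *collapses* if it contains a trapped sphere.

Note that $2V(\varphi)$ is an eigenvalue of the Ricci tensor. We denote by $\mathcal K$ the supremum of $|V(\varphi)|$ over those points of the centre whose future light cones reach $r=\infty$.

#### 1.1.1. Main result

**Theorem 1.2.** *For every sufficiently large $p$ there exist a smooth self-similar solution, an exponent $\gamma\in(0,\frac12)$, an open ball $\mathcal O\subset\varphi_\infty+\mathcal Y$ for some $\varphi_\infty$ as above, a function $e\in C_c^\infty([0,\infty))$, and a Lipschitz function $\Gamma:\mathcal O\to\mathbb R$ with the following properties. The zero set of $\Gamma$ is nonempty, and $\Gamma(\cdot+ae)=\Gamma+a$ wherever both sides are defined. For data in $\mathcal O$:*

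1. *If $\Gamma<0$, the development disperses.*
2. *If $\Gamma=0$, it forms a naked singularity and converges to the self-similar solution in the sense of (4.4).*
3. *If $\Gamma>0$, it collapses, and it contains a trapped sphere of radius $r\simeq\Gamma^\gamma$.*

*On both sides of the threshold,*
$$\mathcal K\simeq|\Gamma|^{-2\gamma}.\tag{1.2}$$
*The implicit constants depend only on $p$ and $\chi$.*

**Remark 1.3.** The threshold is a Lipschitz graph in the direction $e$, so it contains smooth data. Near the threshold, $|\Gamma|$ is comparable to the distance from it. Thus (1.2) is the curvature scaling law of Garfinkle and Duncan [13]. The exponent is the reciprocal of the growth rate of the unstable mode, as predicted by Koike, Hara and Adachi [19].

**Remark 1.4.** The matter in (1.1) satisfies the null and strong energy conditions, but not the weak one. Since $V$ is unbounded below, we do not claim that collapsing solutions settle down to black holes, and we make no statement about a final mass. The theorem is local in the space of data. It does not cover the massless field studied in [5].

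#### 1.1.2. Related results

Self-similar threshold solutions have been observed numerically for wave maps [1], for the focusing wave equation in three dimensions [2], and for the cubic wave equation [14]. In the last case, Glogić and Schörkhuber [15] proved co-dimension one stability of the critical solution in seven dimensions. The paper [21] treats forward-in-time stability of smooth self-similar solutions under perturbations that are small in the critical Sobolev norm.

For the massless scalar field, Christodoulou constructed naked singularities of limited regularity [8] and proved their instability [9]; see [22] for recent stability results. Reiterer and Trubowitz [20] gave a computer-assisted proof that Choptuik's solution exists. Bizoń and Wasserman [3] constructed self-similar wave maps coupled to gravity, and Guo, Hadžić and Jang [16] constructed naked singularities for the Einstein–Euler system. Kehle and Unger [17] showed that extremal black holes occur on a collapse threshold. Threshold naked singularities in $2+1$ dimensions have been announced by Cicortas and Rodnianski.

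To our knowledge, Theorem 1.2 is the first result for the Einstein equations in $3+1$ dimensions that identifies the stable manifold of a self-similar solution with the collapse threshold and proves the scaling law.

We use Christodoulou's reduction of the field equations [6] and the semigroup approach in similarity variables of Donninger and Schörkhuber [11]. The idea of applying a comparison principle to second derivatives is due to Caffarelli and Friedman [4].

### 1.2. Plan of the paper

Section 2 shows that $\varepsilon=p^{-2}$ acts as a coupling constant and that the limit $\varepsilon=0$ is the flat equation $\phi_{tt}-\Delta\phi=e^\phi$. Sections 3 and 4 construct a self-similar solution of this equation, determine its unstable spectrum, and continue it to $\varepsilon>0$. Section 5 follows the two branches of its unstable manifold in flat space.

Two parts of the evolution are not covered by continuous dependence on $\varepsilon$. Dispersal involves arbitrarily many scales and is treated in Section 6. Trapping requires a gravitational effect of order one and is treated in Section 7. Section 8 proves the theorem.

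## 2. Reformulation of the problem in self-similar coordinates

### 2.1. The reduced system

Choose $\varphi_1$ with $\chi=1$ on $[\varphi_1-1,\infty)$, and set $\varepsilon=p^{-2}$ and $\phi=p(\varphi-\varphi_1)$. After multiplying $g$ by a constant, we have $V=-\varepsilon W(\phi)$ with $W=\chi(\varphi_1+\sqrt\varepsilon\phi)e^\phi\geq0$. Write $\overline W=\max(W,|W'|,|W''|)$. For small $\varepsilon$,
$$W=e^\phi\ \text{ if }\phi\geq-\varepsilon^{-1/2},\qquad W=0\ \text{ if }\phi\leq-\varepsilon^{-1},\qquad \overline W\leq(1+C\sqrt\varepsilon)e^\phi.\tag{2.1}$$
Let $g=-4\Omega^2du\,dv+r^2g_{\mathbb S^2}$, with the centre at $u=v$. Then (1.1) reads
$$\partial_u(rr_v)=\partial_v(rr_u)=-\Omega^2(1+2\varepsilon r^2W),\tag{2.2}$$
$$r\phi_{uv}+r_u\phi_v+r_v\phi_u=r\Omega^2W',\tag{2.3}$$
$$\partial_u\partial_v\log\Omega^2=2r^{-2}(\Omega^2+r_ur_v)-2\varepsilon\phi_u\phi_v,\tag{2.4}$$
$$\partial_v(\Omega^{-2}r_v)=-\varepsilon r\Omega^{-2}\phi_v^2,\qquad \partial_u(\Omega^{-2}r_u)=-\varepsilon r\Omega^{-2}\phi_u^2.\tag{2.5}$$
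Set $\lambda=r_v$ and $\nu=-r_u$. By (2.2), $\nu>0$. A sphere is trapped if $\lambda<0$. By (2.5), $r$ is then bounded on its outgoing cone, and hence on all later outgoing cones.

Where $\lambda>0$, let $\partial_r=\lambda^{-1}\partial_v$ and
$$h=\partial_r(r\phi),\qquad l=\log\lambda,\qquad G=\Omega^2/\lambda.$$
On each outgoing cone, $(h,l)$ determines the other quantities:
$$r=\int_u^v\lambda\,dv,\qquad r\phi=\int_0^rh\,dr,\qquad r\nu=\int_0^rG(1+2\varepsilon r^2W)\,dr,$$
$$G=\lambda(u,u)\exp\Big(\varepsilon\int_0^r(h-\phi)^2\frac{dr}r\Big).\tag{2.6}$$
In particular,
$$k:=\nu_r=2\varepsilon rGW+\frac{G-\nu}r,\qquad G-\nu=\frac\varepsilon r\int_0^rG\big[(h-\phi)^2-2r^2W\big]dr.\tag{2.7}$$
The evolution equations are
$$\partial_uh=k(h-\phi)+rGW'(\phi),\qquad\partial_ul=-k.\tag{2.8}$$
As in [6], the remaining field equations follow from the Bianchi identities and regularity at the centre.

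**Lemma 2.1.** *For $j\geq1$, the right-hand sides of (2.8) are smooth maps of $\varepsilon$ and $(h,l)\in C^j\times C^j$ into $C^j$, with derivatives bounded on bounded sets. Hence, on a bounded range of $v$, (2.8) is locally well posed in $C^1$, with continuous dependence on $\varepsilon$. The solution continues as long as $h$, $h_r$ and $l$ are bounded.*

*Proof.* Let $x=v-u$. The averaging operator $f\mapsto x^{-1}\int_0^xf$ is bounded on $C^j$. So $r/x$ and $\phi$ lie in $C^j$, and $(h-\phi)/x$ lies in $C^{j-1}$. The operator $f\mapsto x^{-2}\int_0^xx'^2f\,dx'$ is bounded from $C^{j-1}$ to $C^j$. The first claim now follows from (2.6) and (2.7), and well-posedness follows by Picard iteration along the ingoing rays. Bounds on $h,h_r,l$ give a bound on $k_r$, and hence on $l_v$. ∎

Away from the centre, (2.2)–(2.4) is a semilinear system in $1+1$ dimensions that propagates (2.5). Its solutions continue, whatever the sign of $\lambda$, while $\log r$, $\log\Omega$ and $\phi$ are bounded in $C^1$. This gives the maximal development, as in [7].

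### 2.2. Similarity variables

Fix a large number $L\geq2$, to be chosen in Proposition 6.2. In the *inner region* $\{u<0,\ v\leq L|u|\}$ set
$$\tau=-\log|u|,\qquad y=v/|u|\in[-1,L],\qquad\varrho=|u|\lambda(u,0),$$
$$\Phi=(\hat h,\hat l)=\big(h+2\log\varrho,\ l-l(u,0)\big).$$
Other hatted quantities are computed from $\Phi$ by (2.6) and (2.7) on $[-1,L]$, with $W=e^\phi$. Where $W=e^\phi$, we have $r=\varrho\hat r$, $\phi=\hat\phi-2\log\varrho$ and $|u|\nu=\varrho\hat\nu$, and (2.8) becomes
$$\partial_\tau\Phi+y\partial_y\Phi=\mathbf F_\varepsilon(\Phi):=\begin{bmatrix}\hat k(\hat h-\hat\phi)+\hat r\hat Ge^{\hat\phi}-2-2\hat k(0)\\ \hat k(0)-\hat k\end{bmatrix},\tag{2.9}$$
$$\partial_\tau\log\varrho=-1-\hat k(0).\tag{2.10}$$
We study (2.9) on
$$\mathcal X=\{(\hat h,\hat l)\in C^1([-1,L])^2:\hat l(0)=0\}.$$
It is a smooth perturbation of the strongly continuous semigroup $\Phi\mapsto\Phi(e^{-\tau}\cdot)$. In all applications, $\Phi$ and $\varrho$ are bounded independently of $\varepsilon$. Then $\phi$ is bounded below in the inner region, so $W=e^\phi$ there by (2.1).

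### 2.3. The flat limit

For $\varepsilon=0$, $l=0$ and $W=e^\phi$ we have $r=v-u$. With $t=u+v$, the system becomes
$$\partial_uh=re^\phi,\qquad\text{that is,}\qquad\phi_{tt}-\Delta\phi=e^\phi.\tag{2.11}$$

**Lemma 2.2.** *Let $r=v-u$, and let $w$ be a regular function with $\partial_u\partial_v(rw)\geq rUw$, where $U\geq0$ is continuous. If $\partial_v(rw)\geq d\geq0$ on a segment of an outgoing cone starting at the centre, then $\partial_v(rw)\geq d$ and $w\geq d$ in its future domain of dependence.*

*Proof.* The function $w$ is the mean of $\partial_v(rw)$ over $[u,v]$. Grönwall's inequality shows that the negative part of $\partial_v(rw)$ vanishes. Hence $w\geq0$, and $\partial_v(rw)$ is nondecreasing in $u$. ∎

## 3. ODE analysis of the critical profile

Set $z=-t/r$. The function $\phi_*=f(z)-2\log r$ solves (2.11) if and only if
$$(z^2-1)f''=2-e^f.\tag{3.1}$$

**Proposition 3.1.** *There are an analytic solution $f$ of (3.1) on $(-1,\infty)$ and numbers $1<z_*<z_1$ such that $f'>0$ on $(-1,z_*)$, $f'<0$ on $(z_*,\infty)$, and $f(1)=f(z_1)=\log2$. The function $\phi_*$ is smooth on $\{u<0\}$, including the centre.*

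*Proof.* We solve $(z^2-1)\eta''=2-2e^\eta$ for $\eta=f-\log2$, with $\eta(1)=0$ and $\eta'(1)=E>0$. Since $\eta/(z-1)$ is an average of $\eta'$, Picard iteration for $\eta'$ gives an analytic solution near $z=1$ that depends smoothly on $E$. It extends to $[1,\infty)$ because $\eta''\leq2/(z^2-1)$. To the left of $1$ it is negative, concave and increasing, and it extends to $(-1,1)$.

The equation $(z^2-1)w''+2w=0$ is oscillatory at infinity. By Sturm comparison, $\eta$ has a first zero $z_1>1$, bounded uniformly in $E$. On $(1,z_1)$ it is strictly concave, with a maximum $M$ at some $z_*$.

Let $\mathcal A$ be the set of $E$ for which $\eta'>0$ somewhere beyond $z_1$. Let $\mathcal B$ be the set of $E$ for which, for some $z\geq z_1$, we have $\eta'<0$ on $[z_1,z]$ and
$$\eta'(z)+\log\frac{z+1}{z-1}<0.$$
The left-hand side is decreasing in $z$, so these two open sets are disjoint. Small $E$ belong to $\mathcal A$, because $\eta/E$ converges to an oscillatory solution as $E\to0$.

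As $E\to\infty$ we have $M\to\infty$. Indeed, a bound on $M$ would give $|\eta''|\leq CE$ on $(1,z_1)$, and hence $M\gtrsim E$. The derivative of $\frac12(z^2-1)\eta'^2+2(e^\eta-1-\eta)$ is $z\eta'^2$, so
$$\tfrac12(z_1^2-1)\eta'(z_1)^2\geq\int_1^{z_1}\eta'^2\,dz\geq\frac{4M^2}{z_1-1}.$$
For large $E$ this gives $-\eta'(z_1)>\frac2{z_1-1}\geq\log\frac{z_1+1}{z_1-1}$, so $E\in\mathcal B$.

By connectedness, some $E$ lies in neither set. Beyond $z_1$ the corresponding $\eta$ is strictly convex and decreasing, and $\eta'\to0$. Thus
$$f'(z)=-\int_z^\infty\frac{2-e^{f(s)}}{s^2-1}\,ds.$$
This implies in turn that $e^f\to0$, that $zf'\to-2$, and that $U=f+2\log z$ is bounded at infinity. As a radial function of $\rho=1/z$ in $\mathbb R^3$, $U$ solves $\Delta U=(2-e^U)/(1-\rho^2)$. Its singularity at $\rho=0$ is therefore removable, and $U$ is analytic there. Finally, $\phi_*=U-2\log|t|$. ∎

**Lemma 3.2.** *The function $\beta=(z^2-1)f'+2z$ is positive on $[1,\infty)$. Moreover, $z_*>5/3$.*

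*Proof.* The functions $j_0=f'$ and $j_1=2+zf'=-\rho U'(\rho)$ satisfy
$$((z^2-1)j_0')'=-e^fj_0,\qquad((z^2-1)j_1')'=(2-e^f)j_1.$$
Clearly $j_1>0$ on $[1,z_*]$. Suppose that $j_1$ vanishes beyond $z_*$. By analyticity of $U$ it has a last zero $z_2$. The Wronskian $(z^2-1)(j_1'j_0-j_1j_0')$ has derivative $2j_0j_1$ and vanishes at infinity. At $z_2$ it has the sign that $j_0j_1$ has on $(z_2,\infty)$, a contradiction. Hence $j_1>0$, and $z\beta=(z^2-1)j_1+2>0$.

Next, let $\Pi=4-e^f+zf'-\frac12(z^2-1)f'^2$. By (3.1),
$$(z^2-1)\Pi'-z\Pi=-\tfrac12\beta j_1<0.$$
So $\Pi/\sqrt{z^2-1}$ decreases to zero, and $\Pi>0$. Evaluating at $z_*$ gives $\max e^f<4$.

Suppose that $z_*\leq5/3$. Then $w=z^{-1}-\frac35$ is nonnegative on $[1,z_*]$, and there
$$((z^2-1)w')'+e^fw\leq4z^{-1}-2z^{-3}-\tfrac{12}5\leq\tfrac83\sqrt{\tfrac23}-\tfrac{12}5<0.$$
Thus $(z^2-1)(j_0w'-j_0'w)$ is strictly decreasing on $[1,z_*]$. It vanishes at $1$ and is nonnegative at $z_*$, a contradiction. ∎

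The function $h_*=\partial_v(r\phi_*)$ satisfies
$$h_*=f-(1+z)f'-2-2\log r,\qquad r\partial_rh_*=(1+z)^2f''-2.$$
Consequently,
$$\max(h_*+2,\phi_*)\leq f(0)-2\log r,\qquad|r\partial_rh_*|\leq4\qquad\text{for }v\geq|u|.\tag{3.2}$$

## 4. The linearised evolution

Let $\Phi_*=(\hat h_*,0)$ be the equilibrium of (2.9) at $\varepsilon=0$ given by $\phi_*$, and let $\mathbf L=-y\partial_y+\mathbf F_0'(\Phi_*)$. The free semigroup equals a rank one operator plus $O(e^{-\tau})$. The operator $\mathbf F_0'(\Phi_*)$ gains one derivative, so it is compact. Hence the semigroup generated by $\mathbf L$ has essential growth bound at most $-1$. By [12, Theorem V.3.1], it splits into a decaying part and the contributions of finitely many eigenvalues with nonnegative real part. The same holds in $C^j$ for every $j\geq1$.

### 4.1. Spectral analysis

**Proposition 4.1.** *The spectrum of $\mathbf L$ in $\{\operatorname{Re}\zeta\geq0\}$ consists of two algebraically simple eigenvalues, $1$ and $\Lambda>2$. The eigenfunctions are*
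$$\mathbf g_1=\big((1+y)\hat h_*'+2,\,0\big),\qquad\mathbf g=\big(e(1+y),\,0\big),$$
*where $e\in C_c^\infty([0,\infty))$ is strictly positive on $[0,L+1]$.*

*Proof.* **Step 1: reduction to an ODE.** The second component of a generalised eigenfunction vanishes, since it evolves freely and decays. An eigenfunction therefore corresponds to a solution $w=r^{-\zeta}\psi(z)$ of the linearisation of (2.11), such that $rw$ is $C^2$ and vanishes at the centre. The equation for $\psi$ is
$$(z^2-1)\psi''+2\zeta z\psi'+(\zeta(\zeta-1)+e^f)\psi=0.\tag{4.1}$$
The Frobenius indices at $z=1$ are $0$ and $1-\zeta$. For $\operatorname{Re}\zeta\geq0$ and $\zeta\neq0$, every $C^2$ solution is a multiple of the analytic solution $\psi_\zeta$ with $\psi_\zeta(1)=1$.

As in [21], we pass to a Schrödinger equation. Set $\kappa=\zeta-1$, $z=\coth x$ and $Y=Y_\kappa=(\sinh x)^{-\kappa}\psi_\zeta$. Then $rw=(t^2-r^2)^{-\kappa/2}Y$ and
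$$Y''=(\kappa^2-q)Y,\qquad q=\frac{e^f}{\sinh^2x},\qquad-\frac{q'}q=\beta.$$
The function $q$ is smooth and positive on $[0,\infty)$, and $Y\sim2^\kappa e^{-\kappa x}$ at infinity. The number $\zeta$ is an eigenvalue if and only if $Y_\kappa(0)=0$.

Define $x_*$ by $\coth x_*=z_*$. By Lemma 3.2, $\beta>0$ and $x_*<\log2$. On $[x_*,\infty)$ we have $f'(z)\geq0$, and hence $\beta\geq2$.

**Step 2: a sign condition.** Let $J=\operatorname{Im}(Y'\overline Y)/\operatorname{Im}\kappa$. For real $\kappa$ this is understood as its limit $Y\partial_\kappa Y'-Y'\partial_\kappa Y$. We claim that
$$J(0)<0\qquad\text{if }\operatorname{Re}\kappa\geq-1,\ \kappa\neq-1.\tag{4.2}$$
Set $X=Y'+\kappa Y$ and $P=|X|^2/q+|Y|^2>0$. Since $X'=\kappa X-qY$,
$$J'=2\operatorname{Re}\kappa\,|Y|^2,\qquad(P+J)'=(2\operatorname{Re}\kappa+\beta)\frac{|X|^2}q.$$
At infinity, $X/Y=\frac q{2(\kappa+1)}(1+O(e^{-2x}))$, locally uniformly in $\kappa$. Also $|Y|^2+J=\operatorname{Im}(X\overline Y)/\operatorname{Im}\kappa$. Hence
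$$P+J=q|Y|^2\Big(-\frac1{4|\kappa+1|^2}+O(e^{-2x})\Big),$$
which is negative for large $x$. If $\operatorname{Re}\kappa\geq0$, then $P+J$ is nondecreasing on $[0,\infty)$, and (4.2) follows.

Now let $\sigma=-\operatorname{Re}\kappa\in(0,1]$. Then $P+J$ is nondecreasing on $[x_*,\infty)$, so $Q=-J/P$ satisfies $Q(x_*)>1$. While $0\leq Q\leq1$,
$$Q'=\frac{2\sigma(1-Q)|Y|^2+(2\sigma-\beta)Q|X|^2/q}P\leq2\max(Q,1-Q).$$
So $Q$ needs an interval of length at least $\log2$ to pass from $0$ to $1$. Since $x_*<\log2$, we get $Q(0)>0$. This proves (4.2).

It follows that all zeros of $Y_\kappa(0)$ in this range of $\kappa$ are real and simple.

**Step 3: counting the zeros.** For real $\kappa>-1$, let $\vartheta(\kappa)$ be the value at $x=0$ of the Prüfer angle of $Y_\kappa$. This angle has tangent $Y/Y'$ and is normalised to lie in $(0,\pi)$ for large $x$. By (4.2),
$$\vartheta'(\kappa)=-\frac{J(0)}{Y(0)^2+Y'(0)^2}>0.$$
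The function $Y_0$ is a multiple of $f'(\coth x)$, and its zeros are $0$ and $x_*$. So $\vartheta(0)=-\pi$. For large $\kappa$, $Y_\kappa$ has no zeros, so $\vartheta>0$. Hence exactly one $\kappa>0$ is a zero of $Y_\kappa(0)$. We call it $\Lambda-1$. The corresponding $Y$ is positive on $(0,\infty)$.

A zero $\kappa\in(-1,0)$ would have $\vartheta\leq-2\pi$. Then $Y_\kappa$ would have three zeros in $[0,\infty)$. Sturm comparison would give two zeros of $Y_0$ in $(0,\infty)$, which is false.

**Step 4: the case $\zeta=0$.** A $C^2$ solution of (4.1) now vanishes at $z=1$, so $\psi\sinh x$ is a multiple of $Y_1$. Compare (4.1) with the equation for $\eta=f-\log2$, using $2e^\eta>2(e^\eta-1)/\eta$ for $\eta>0$. This shows that $\psi$ has a zero in $(1,z_1)$. Hence $-\pi<\vartheta(1)<0$. So $0$ is not an eigenvalue, and $\Lambda>2$.

**Step 5: simplicity and positivity.** A Jordan chain would give a solution $r^{-\zeta}(\tilde\psi-\psi_\zeta\log r)$. Here $\tilde\psi-\partial_\zeta\psi_\zeta$ is a $C^2$ solution of (4.1), hence a multiple of $\psi_\zeta$. The condition at the centre would then force $\partial_\kappa Y_\kappa(0)=0$, contradicting Step 2. The eigenfunction $\mathbf g_1$ comes from time translation.

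On $(-1,1)$ we have
$$((1-z^2)^\Lambda\psi_\Lambda')'=(1-z^2)^{\Lambda-1}(\Lambda(\Lambda-1)+e^f)\psi_\Lambda.$$
So $\psi_\Lambda$ increases as $z$ decreases from $1$, and $w=r^{-\Lambda}\psi_\Lambda$ is positive for $r>0$. The function $\partial_v(rw)$ tends to zero as $u\to-\infty$, and its $u$-derivative is $re^{\phi_*}w$. It is therefore strictly positive. We let $e$ be a smooth extension of its values on $u=-1$, $r\leq L+1$. ∎

### 4.2. Continuation to small coupling

**Proposition 4.2.** *For small $\varepsilon\geq0$, (2.9) has a smooth equilibrium $\Phi_\varepsilon=\Phi_*+O(\varepsilon)$. The following hold with constants independent of $\varepsilon$.*

*(a) The semigroup of the linearisation at $\Phi_\varepsilon$ satisfies*
$$\|\mathbf S_\varepsilon(\tau)\mathbf d-e^{\Lambda_\varepsilon\tau}\ell_\varepsilon(\mathbf d)\mathbf g_\varepsilon\|\leq Ce^{2\tau}\|\mathbf d\|.\tag{4.3}$$
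*Here $\Lambda_\varepsilon\in\mathbb R$, $\mathbf g_\varepsilon\in\mathcal X$ and $\ell_\varepsilon\in\mathcal X^*$ converge to $\Lambda$, $\mathbf g$ and $\ell_0$ as $\varepsilon\to0$, and $\ell_0(\mathbf g)=1$.*

*(b) Let $\mathbf P_0$ be the spectral projection of $\mathbf L$ onto $\operatorname{span}\{\mathbf g_1,\mathbf g\}$. On a fixed neighbourhood of $\Phi_*$ there is a continuous map*
$$\Theta_\varepsilon(\Phi)=\mathbf P_0(\Phi-\Phi_*)+O(\varepsilon+\|\Phi-\Phi_*\|^2)$$
*with values in $\operatorname{rg}\mathbf P_0$. If $\Theta_\varepsilon(\Phi(0))=0$, then the solution of (2.9)  is global and, for some $\omega>0$,*
$$\|\Phi(\tau)-\Phi_\varepsilon\|_{\mathcal X}\leq Ce^{-\omega\tau}\|\Phi(0)-\Phi_\varepsilon\|_{\mathcal X}.\tag{4.4}$$

*Proof.* Since $\mathbf L$ is invertible, the implicit function theorem on its domain gives $\Phi_\varepsilon$.

To see that it is smooth, suppose that $\Phi_\varepsilon\in C^j$. Away from $y=0$, the equation gives $C^{j+1}$ directly. Near $y=0$, the functions $\hat k,\hat\phi,\hat r,\hat G$ are $C^{j+1}$, and by the second equation so is $\hat l$. The function $w=\hat he^{\hat l}$ solves $yw'-\hat k(0)w=F$ with $F\in C^{j+1}$. Since $|\hat k(0)|<1$, we have $w'(y)=\int_0^1s^{-\hat k(0)}F'(sy)\,ds$, so $w\in C^{j+1}$.

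In operator norm, $\mathbf S_\varepsilon(\tau)=\mathbf S_0(\tau)+O(\varepsilon)$ for $\tau\leq1$. Perturbation theory for $\mathbf S_\varepsilon(1)$ gives (a). It also gives a rank two spectral projection $\mathbf P_\varepsilon=\mathbf P_0+O(\varepsilon)$ with $\|\mathbf S_\varepsilon(\tau)(1-\mathbf P_\varepsilon)\|\leq Ce^{-2\omega\tau}$.

Let $\mathbf N$ be the quadratic remainder of $\mathbf F_\varepsilon$ at $\Phi_\varepsilon$. For small $\mathbf d$, solve
$$\begin{aligned}\mathbf D(\tau)={}&\mathbf S_\varepsilon(\tau)(1-\mathbf P_\varepsilon)\mathbf d+\int_0^\tau\mathbf S_\varepsilon(\tau-\sigma)(1-\mathbf P_\varepsilon)\mathbf N(\mathbf D(\sigma))\,d\sigma\\&-\int_\tau^\infty\mathbf S_\varepsilon(\tau-\sigma)\mathbf P_\varepsilon\mathbf N(\mathbf D(\sigma))\,d\sigma\end{aligned}$$
by contraction in the norm $\sup_\tau e^{\omega\tau}\|\mathbf D(\tau)\|$. Set $\Theta_\varepsilon(\Phi_\varepsilon+\mathbf d)=\mathbf P_0(\mathbf d-\mathbf D(0))$. The vector $\mathbf d-\mathbf D(0)$ lies in $\operatorname{rg}\mathbf P_\varepsilon$, on which $\mathbf P_0$ is injective. This proves (b). ∎

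The equilibrium $\Phi_\varepsilon$ is the self-similar solution of Theorem 1.2. Let $\alpha_\varepsilon=1+\hat k(0)=1+O(\varepsilon)$, evaluated at $\Phi_\varepsilon$. We define
$$\gamma=\alpha_\varepsilon/\Lambda_\varepsilon\in(0,\tfrac12).$$

## 5. The unstable branches in flat space

In this section $\varepsilon=0$ and $l=0$. Since $\|\mathbf S_0(\tau)\|\leq Ce^{\Lambda\tau}$, the equation
$$\mathbf D(\tau)=\pm e^{\Lambda\tau}\mathbf g+\int_{-\infty}^\tau\mathbf S_0(\tau-\sigma)\mathbf N(\mathbf D(\sigma))\,d\sigma$$
can be solved by contraction for very negative $\tau$, in every $C^j$. This gives smooth solutions
$$\Psi_\pm(\tau)=\Phi_*\pm e^{\Lambda\tau}\mathbf g+O(e^{2\Lambda\tau}),\qquad\tau\to-\infty.\tag{5.1}$$
Let $\phi_\pm$ and $h_\pm$ be the corresponding solutions of (2.11). Fix a very negative $u^0$. By positivity of $e$ and Lemma 2.2, there is $d>0$ such that
$$\pm(h_\pm-h_*)\geq d,\qquad\pm(\phi_\pm-\phi_*)\geq d\tag{5.2}$$
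in the inner region for $u\geq u^0$, as long as the solutions exist.

**Lemma 5.1.** *The solution $\Psi_-$ exists for all $\tau$ and satisfies $\hat h_-\leq\hat h_*$. Moreover, $\hat h_-\to-\infty$ uniformly as $\tau\to\infty$.*

*Proof.* The function $h_-$ increases in $u$ and is bounded above by $h_*$. Since $\partial_uh_r=e^\phi(1+h-\phi)$, the solution exists in the whole inner region.

Let $\theta=e^{-d}<1$. By (5.2), $\partial_uh_-\leq\theta\partial_uh_*$. So $h_-\leq\theta h_*+C$, and hence $\phi_-\leq\theta\phi_*+C$. This gives $\partial_uh_-\leq C|u|^{1-2\theta}$, which is integrable up to $u=0$. Thus $h_-$ is bounded for $u\geq u^0$, and $\hat h_-=h_--2\tau$. ∎

For $\phi_+$, blowup alone would not be enough. We need a singularity that appears away from the centre before any singularity at the centre can reach it.

**Lemma 5.2.** *There are $u_*<v_1<v_2$ such that $\phi_+$ is smooth on $\{v\leq v_1\}$ and on $\{u<u_*,\ v\leq v_2\}$, and*
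$$\limsup_{u\uparrow u_*}\ \max_{v_1\leq v\leq v_2}\phi_+(u,v)=\infty.$$

*Proof.* Let $\mathcal Q$ be the maximal domain of $\phi_+$. It is a relatively open past set, and the solution extends wherever it stays bounded above. Let $u_0=\sup\{u:(u,u)\in\mathcal Q\}$. By (5.2), $u_0\leq0$.

It suffices to find a point $(u,v_2)\notin\mathcal Q$ with $u<u_0$. We can then take the least such $u$ as $u_*$, and any $v_1\in(u_*,u_0)$. So suppose that $\{u<u_0\}\subset\mathcal Q$. Write $\phi=\phi_+$, $t_0=2u_0$ and $X_0=(t_0,0)\in\mathbb R^{1+3}$.

*An integral bound.* Near $X_0$, $\phi$ is bounded below, so $|\phi|\leq Ce^{\phi/5}$. Consider a ball of radius $2\delta$ in $\{u<u_0\}$, and test (2.11) with the tenth power of a cutoff adapted to it. Hölder's inequality shows that the mean of $e^\phi$ over the concentric ball of radius $\delta$ is at most $C\delta^{-5/2}$. For $t<t_0$, the distance to $\{u\geq u_0\}$ is comparable to the distance to $X_0$. Summing over dyadic shells gives
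$$\int_{\{t<t_0,\ |X-X_0|<\delta\}}e^\phi\,dX\leq C\delta^{3/2}.\tag{5.3}$$

*The case $u_0=0$.* As in Lemma 5.1, (5.2) gives $\phi\geq e^d\phi_*-C$ in the past cone of $X_0$. Thus $\phi-\phi_*\to\infty$ at $X_0$, and repeating the argument gives $\phi\geq2\phi_*-C$. Then $e^\phi\gtrsim|t|^{-4}$ in this cone, contradicting (5.3).

*The case $u_0<0$.* Let $T=-t\partial_t-\mathbf x\cdot\nabla$ and $Z=T\phi-2$. With $\Box=\partial_t^2-\Delta$,
$$\Box Z=e^\phi Z,\qquad\Box\Delta\phi=e^\phi\Delta\phi+e^\phi|\nabla\phi|^2.$$
On $u=u^0$ we have $\partial_v(rZ)=\partial_\tau\hat h_+$, which is strictly positive by (5.1) and (2.9). Lemma 2.2 therefore gives $\Delta\phi+C_0Z\geq0$ for some $C_0>0$. Hence $(\Delta+C_0T)e^\phi\geq0$. In the variables $\xi=\mathbf x/|t|$ and $\sigma=(2C_0t^2)^{-1}$, which are regular near $X_0$, this reads
$$(\partial_\sigma+\Delta_\xi)e^\phi\geq0.$$
Take a point at time $t$ in the past cone of $X_0$. Apply the mean value inequality for subsolutions of the heat equation, with time reversed, on a cylinder in $\{t<t_0\}$ of radius $\delta\simeq(t_0-t)^{1/2}$ and height $\delta^2$. By (5.3),
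$$e^\phi\leq C\delta^{-5}\delta^{3/2}\leq C(t_0-t)^{-7/4}.$$
So $\partial_uh\leq C(u_0-u)^{-3/4}$, and $h$ is bounded in the cone near $X_0$. Hence $X_0\in\mathcal Q$, a contradiction. ∎

## 6. Estimates in the exterior and in the future

Let $D=\nu^{-1}\partial_u$, so that $Dr=-1$. Let $N=G/\nu=(1-2m/r)^{-1}$. Along an ingoing ray, the affine length element is proportional to $\Omega^2du=N\lambda\,|dr|$.

**Lemma 6.1.** *Let $0<\theta\leq1$. Suppose that $|rh_r|\leq A\theta$ and $r^2\overline W\leq A\theta^2$ on an outgoing cone, from the centre to a given point. If $\varepsilon\leq\varepsilon_0(A)$, then at that point $|h-\phi|\leq A\theta$ and*
$$|N-1|+\Big|\frac{r\nu_r}\nu\Big|+r|Dl|+r|Dh-rW'|+r^2\big|Dh_r-W'-(h-\phi)W''\big|\leq C_A\varepsilon\theta^2.$$

*Proof.* The function $h-\phi=r\phi_r$ is the mean of $rh_r$. Since $G$ is increasing in $r$, (2.7) bounds $N-1$. With $w=r\nu_r/\nu$, we have
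$$w=N(1+2\varepsilon r^2W)-1,\qquad rN_r=N\big(\varepsilon(h-\phi)^2-w\big).$$
So $w$, $rN_r$ and $rw_r$ are $O_A(\varepsilon\theta^2)$. The remaining bounds follow from
$$Dl=-\frac wr,\qquad Dh=w\phi_r+NrW',\qquad Dh_r=\partial_r(Dh)+\frac wr(Dh+h_r),$$
together with $r\phi_{rr}=h_r-2\phi_r$. ∎

### 6.1. The exterior region

Fix $b_0$ and $b$ with $e^{f(0)}<b_0<b<2$. Set $R=e^{1/\varepsilon}$ and
$$H_b(r)=\log b-2-2\log\min(r,R).$$
Regard $h_*$ on $u=-1$ as a function of $r$. Choose a smooth nondecreasing function $\varsigma$, equal to the identity on $[0,1]$ and constant on $[2,\infty)$. The reference datum is
$$h_{\rm ref}(r)=h_*\big(R\,\varsigma(r/R)\big).$$
For $r\geq2R$ it equals a constant $h_\infty$, near which $W$ vanishes.

Given a datum $h_0\in h_\infty+\mathcal Y$ and $s\in\mathbb R$, we use the gauge $r=e^s(v+1)$ on the initial cone $u=-1$. Then
$$\Phi(0)=\iota_sh_0:=\big(h_0(e^s(1+y))+2s,\ 0\big).$$

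**Proposition 6.2.** *If $L$ is large, the following holds for every $A$, once $\varepsilon$, $|s|$ and $\|h_0-h_{\rm ref}\|_{\mathcal Y}$ are small. Suppose that for $0\leq\tau\leq\bar\tau$,*
$$\|\Phi\|_{\mathcal X}\leq A,\qquad|\hat l|\leq\tfrac1{10},\qquad\max(\hat h+2,\hat\phi)\leq\log(b_0/\hat r^2)\ \text{ at }y=L.\tag{6.1}$$
*Then the solution exists for $\tau\leq\bar\tau$ and all $v$. It has $\lambda>0$, and $r\to\infty$ on each outgoing cone. Moreover, $|rh_r|\leq A_1(A)$ everywhere, and $h\leq H_b(r)$ for $v\geq L|u|$.*

*For $v\geq L$, both $h$ and $\phi$ equal $h_\infty+O(r^{-1/2})$, and the ingoing rays have bounded normalised affine length. These last bounds may depend on $\varepsilon$, but not on $\bar\tau$.*

*Proof.* Each ingoing ray with $v>0$ enters the exterior $\{v\geq L|u|\}$ either at $y=L$ or on the initial cone. At that point $h\leq H_{b_0}$, by (6.1) and (3.2). Choose $A_1\geq2$ such that $|rh_r|\leq A_1/2$ in the inner region and on the initial cone, and $r^2\overline W\leq A_1$ in the inner region.

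On a bounded range of $v$, make the bootstrap assumptions $h\leq H_b$ and $|rh_r|\leq A_1$ in the exterior. Integrating $\partial_r(r\phi)=h$ from $y=L$ gives $\phi\leq H_b+2$. By (2.1), $r^2\overline W\leq2$ in the exterior. So Lemma 6.1 applies with $\theta=1$.

In particular, $\nu/\sqrt r$ decreases along outgoing cones. Comparing with its value at $y=L$, we find along ingoing rays
$$-\partial_\tau\sqrt r=\frac{|u|\nu}{2\sqrt r}\leq\frac{\sqrt\varrho\,\hat\nu(L)}{2\sqrt{\hat r(L)}}\leq\sqrt{\varrho/L}.\tag{6.2}$$
By (2.10), $\partial_\tau\log\varrho\leq-\frac12$. At entry, $r\geq\varrho L/2$. So $\log r$ changes by at most $C/L$ along the exterior part of the ray, with $C$ an absolute constant.

Lemma 6.1 gives $r|Dh|\leq3$ and $r|D(rh_r)|\leq3(1+A_1)$. Hence $h-H_b(r)$ changes by at most $C/L$, and $rh_r$ by at most $CA_1/L$. Both assumptions improve if $L$ is large, depending only on $b/b_0$. Since $l$ changes by $O_A(\varepsilon)$, Lemma 2.1 gives existence.

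For $v\geq L$, (6.2) shows that $\log r$ changes by $O(r^{-1/2})$. So $h=h_\infty+O(r^{-1/2})$. The same follows for $\phi$ by integrating from $v=L$, where $|h-\phi|\leq A_1$. Then (2.6) gives $G(u,v)\leq CG(u,L)$, and hence $\nu(u,v)\leq C\nu(u,L)$. The total decrease of $r$ along an ingoing ray is therefore bounded. Since $N\lambda$ changes by a bounded factor, so is the affine length. ∎

### 6.2. The forward region

The next result controls the expanding phase. Its hypotheses allow a large self-similar tail over arbitrarily many scales.

**Proposition 6.3.** *Let $\varepsilon\leq\varepsilon_0(A)$. Suppose that $C^1$ data on an outgoing cone satisfy $h\leq H_b(r)$, $|rh_r|\leq A$, and $h\to h_\infty$ as $r\to\infty$. Then their development disperses, and $\sup\phi\leq\sup h|_{\rm initial}+C$.*

*Proof.* Relabel the null coordinates so that the cone is $u=0$ and $r=v$ on it. On a bounded range of $v$, assume that
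$$|l|\leq\sqrt\varepsilon,\qquad|h_r|\leq A_2/v,\qquad\overline W\leq2(u+v)^{-2}.\tag{6.3}$$
These hold for small $u$ if $A_2>A$. They imply $r=(v-u)(1+O(\sqrt\varepsilon))$, and Lemma 6.1 applies with $\theta=(v-u)/v$. Integrating along an ingoing ray, on which $r\leq v$, gives
$$|l|\leq C_{A_2}\varepsilon,\qquad|h(u,v)-h(0,v)|\leq\int_r^v\frac{2r'\,dr'}{(2v-r')^2}+O(\sqrt\varepsilon)\leq C.\tag{6.4}$$

Let $B=\log b-2\log(u+v)$. Then
$$\partial_v\big((v-u)B\big)=\log b-2-2\log v+\int_{v-u}^v\frac{2r'\,dr'}{(2v-r')^2}.$$
For $v\leq R$, (6.4) therefore gives $h\leq\partial_v((v-u)B)+O(\sqrt\varepsilon)$. The right-hand side has bounded mean oscillation on $[u,v]$. Averaging with the weight $\lambda=1+O(\sqrt\varepsilon)$ yields $\phi\leq B+O(\sqrt\varepsilon)$. Since $b<2$, this improves the last assumption in (6.3). For $v\geq R$, averaging (6.4) gives $\phi\leq C-2\log R$, so $\overline W=0$.

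By (6.4), $|h(u,v)-h(u,v')|\leq C+A\log(v/v')$ for $v'\leq v$. So $|h-\phi|\leq C_A$, with $C_A$ independent of $A_2$. Integrating the estimate for $Dh_r$ gives $v|h_r|\leq C_A+C_{A_2}\varepsilon$. For large $A_2$ this closes the bootstrap, and the solution exists for $0\leq u\leq v<\infty$.

Since $\lambda\simeq N\simeq1$, no sphere is trapped and the centre has infinite proper time. The ingoing rays have affine length comparable to $v$, so null infinity is complete.

Finally, let $\bar d=\limsup_{v\to\infty}\sup_u|h-h_\infty|$, which is finite by (6.4). By averaging, the corresponding quantity for $\phi$ is at most $\bar d$. For $v\geq R$ we have $Dh=-(h-\phi)Dl$, and $\int|Dl|\,|dr|\leq C_{A_2}\varepsilon$ on each ingoing ray. Thus $\bar d\leq2C_{A_2}\varepsilon\bar d$, so $\bar d=0$. By (2.7), $m/r\to0$ as well. ∎

## 7. Formation of trapped surfaces

Let $u_*,v_1,v_2$ be as in Lemma 5.2. Take $u^0<u_*-1$ so negative that $L|u^0|\geq v_2+1$.

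**Proposition 7.1.** *Consider solutions with couplings $\varepsilon_n\to0^+$ and potentials $W_n\geq0$ that equal $e^\phi$ for $\phi\geq-\varepsilon_n^{-1/2}$. Suppose that their data $(h,l)$ on $\{u=u^0,\ v\leq L|u^0|\}$ converge in $C^1$ to $(h_+,0)$. Then, for large $n$, there is a trapped sphere with $u<v_1$ and $r\simeq1$.*

*Proof.* Choose $u_1<u_*<u_2<\frac12(u_*+v_1)$ with $u_2-u_1$ small. Then choose $0<\delta<\frac12(u_2-u_*)$ such that $\phi_+$ is regular on the two past edges of
$$\mathcal R=[u_1,u_2]\times[v_1,v_2+\delta].$$
By Lemma 2.1, the solutions converge to the flat one on these edges, and locally uniformly on $\{u<u_*,\ v\leq v_2\}$. We drop the index $n$. The constants $C,c$ below depend only on $u_*,v_1,v_2$. The constants $C_1,c_1$ may also depend on $u_1,u_2,\delta$.

Suppose that $\mathcal R$ contains no trapped sphere with $r\geq\frac14(v_1-u_*)$. By continuity along outgoing rays, $\lambda\geq0$ wherever the solution exists in $\mathcal R$. Set
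$$S=r\Omega^2e^\phi,\qquad I(u,v)=\int_{u_1}^u\int_{v_1}^vS,\qquad M=\varepsilon^{-1/4}.$$
Let $\mathcal D$ be the set of points of $\mathcal R$ on whose past rectangle the solution exists with $I\leq M$ and $\phi\geq-\varepsilon^{-1/2}$.

**Step 1: bounds in $\mathcal D$.** Fix a point of $\mathcal D$. Suprema and integrals refer to its past rectangle, and $I$ denotes the value at this point. Monotonicity of $r$ gives $r\simeq1$. Integrating (2.2) in $u$ and using $\lambda\geq0$ gives
$$\lambda\leq C,\qquad\int(\Omega^2+\varepsilon S)\,du\leq C.\tag{7.1}$$
Integrating (2.2) in $v$ gives
$$\bar\nu(u):=\sup_v\nu\leq C+C\int(\Omega^2+\varepsilon S)\,dv.\tag{7.2}$$
In particular, $\int\bar\nu\,du\leq C$.

Write (2.3) as $\partial_u(r\phi_v)=S-\lambda\phi_u$ and $\partial_v(r\phi_u)=S+\nu\phi_v$. With $a(v)=\sup_u|\phi_v|$, we obtain
$$|\phi_u|\leq C_1+C\int S\,dv+C\bar\nu\int_{v_1}^va,$$
$$a(v)\leq C_1+C\int S\,du+CI+C\int_{v_1}^va.$$
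By Grönwall's inequality,
$$\sup|\phi|+\int\sup_u|\phi_v|\,dv+\int\sup_v|\phi_u|\,du\leq C_1+CI.\tag{7.3}$$
So $\varepsilon\iint|\phi_u\phi_v|\leq\varepsilon(C_1+CM)^2\leq1$. Now (2.4) gives $\Omega\simeq1$.

For fixed $\varepsilon$, $S$ is thus bounded on $\mathcal D$, and so are the first derivatives of $r,\phi,\Omega$. Hence $\mathcal D$ is closed, and the solution extends to a neighbourhood of it in $\mathcal R$. By (7.3), the condition on $\phi$ is never saturated. So an outgoing ray in $\mathcal R$ can leave $\mathcal D$ only at a point where $I=M$.

**Step 2: growth of $I$.** By (2.2) and (7.2),
$$\iint|r_{uv}|\leq C\iint(\nu+\Omega^2+\varepsilon S)\leq C(u_2-u_1+\varepsilon M).$$
Integrate $(r\phi)_{uv}=S+\phi r_{uv}$ and use (7.3). If $u_2-u_1$ was chosen small enough, this gives $r\phi\geq\frac12I-C_1$. Therefore
$$I_{uv}=S\geq c_1e^{cI}\quad\text{in }\mathcal D.\tag{7.4}$$
Suppose that $\mathcal D$ contains a square of side $\delta$ with past corner $(u',v')$, and let $I_0=I(u',v')$. On this square, $I\geq I_0+c_1\int_{u'}^u\int_{v'}^ve^{cI}$. Comparison with the explicit solution of Liouville's equation gives
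$$I\geq I_0-\frac2c\log\Big(1-\tfrac12cc_1e^{cI_0}(u-u')(v-v')\Big).$$
As $I$ is finite, $I_0\leq C_1$. By (7.3), $\phi(u',v')\leq C_1$.

By Lemma 5.2, there is a fixed point with $u_1<u'<u_*$ and $v_1\leq v'\leq v_2$ at which $\phi_+$ exceeds this bound. Hence $(u_*+\delta,v_2+\delta)\notin\mathcal D$ for large $n$.

**Step 3: contradiction.** For each $u\in[u_*+\delta,u_2]$, the function $I(u,\cdot)$ thus increases from $0$ to $M$ inside $\mathcal D$. By (7.1), $I_v\leq C/\varepsilon$. So the set of $v$ with $M/2\leq I\leq M$ has length at least $c\varepsilon M$. By (7.4) and (7.1),
$$c_1\varepsilon Me^{cM/2}\leq\iint_{\mathcal D}S\leq\frac C\varepsilon.$$
Since $M=\varepsilon^{-1/4}$, this is impossible for small $\varepsilon$. ∎

## 8. Proof of the main result

### 8.1. Departure from the critical solution

**Lemma 8.1.** *Let $\varepsilon_n\to0$, and write $\Lambda_n=\Lambda_{\varepsilon_n}$. Let $\Phi_n^0$ solve (2.9) with $\|\Phi_n^0(\tau)-\Phi_{\varepsilon_n}\|\leq\delta_ne^{-\omega\tau}$, where $\delta_n\to0$. Let $\Phi_n$ be the solution with data $\Phi_n^0(0)+\mathbf d_n$, where*
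$$\mathbf d_n\to0,\qquad\pm\ell_0(\mathbf d_n)\geq c\|\mathbf d_n\|>0.$$
*Define $\tau_n$ by $e^{-\Lambda_n\tau_n}=|\ell_0(\mathbf d_n)|$. Then, for every $\bar\sigma$ in the lifespan of $\Psi_\pm$,*
$$\sup_{0\leq\tau\leq\tau_n+\bar\sigma}\|\Phi_n(\tau)-\Psi_\pm(\tau-\tau_n)\|\to0.$$
*On this interval, $\varrho(\tau)\simeq\varrho(0)e^{-\alpha_{\varepsilon_n}\tau}$, uniformly in $n$.*

*Proof.* The difference $\mathbf D=\Phi_n-\Phi_n^0$ solves the linearised equation at $\Phi_{\varepsilon_n}$, with a source bounded by $C(\delta_ne^{-\omega\tau}+\|\mathbf D\|)\|\mathbf D\|$. Write $\sigma=\tau-\tau_n$. By (4.3) and a continuity argument, there is a fixed $\sigma_0$ such that, for $\sigma\leq\sigma_0$,
$$\|\mathbf D(\tau)\|\leq Ce^{\Lambda_n\sigma},\qquad\|\mathbf D(\tau)-\mathbf S_{\varepsilon_n}(\tau)\mathbf d_n\|\leq C(\delta_ne^{\Lambda_n\sigma}+e^{2\Lambda_n\sigma}).\tag{8.1}$$
Since $\Lambda>2$, we have $\mathbf S_{\varepsilon_n}(\tau_n+\sigma)\mathbf d_n\to\pm e^{\Lambda\sigma}\mathbf g$. So $\mathbf E_n(\sigma)=\Phi_n(\tau_n+\sigma)-\Psi_\pm(\sigma)$ satisfies $\limsup_n\|\mathbf E_n(\sigma)\|\leq Ce^{2\Lambda\sigma}$.

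Now $\mathbf E_n$ solves the flat linearised equation, with a source bounded by $(Ce^{\Lambda\sigma}+o(1))\|\mathbf E_n\|+C\varepsilon_n$. Grönwall's inequality on $[\sigma',\sigma]$ gives
$$\limsup_n\|\mathbf E_n(\sigma)\|\leq Ce^{\Lambda(\sigma-\sigma')}e^{2\Lambda\sigma'}.$$
Letting $\sigma'\to-\infty$ shows that $\mathbf E_n(\sigma)\to0$. Continuous dependence gives uniform convergence on compact intervals up to $\bar\sigma$. For very negative $\sigma$, both solutions are close to $\Phi_*$ by (8.1) and (5.1). This proves the first claim.

Finally, $\int_0^{\tau_n+\bar\sigma}\|\Phi_n-\Phi_{\varepsilon_n}\|\,d\tau$ is bounded by (8.1). The second claim follows from (2.10). ∎

### 8.2. The three outcomes

Let $\mathcal M_\delta$ be the set of data $\pi$ with $\|\pi-h_{\rm ref}\|_{\mathcal Y}\leq\delta$ such that $\Theta_\varepsilon(\iota_s\pi)=0$ for some $|s|\leq\delta$.

**Proposition 8.2.** *There are $K,\delta,\varepsilon_0>0$ such that the following hold for $0<\varepsilon\leq\varepsilon_0$.*

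*(a) Every $\pi\in\mathcal M_\delta$ forms a naked singularity and satisfies (4.4).*

*(b) Let $h_0=\pi+ae+\tilde h$, where $\pi\in\mathcal M_\delta$, $\|h_0-h_{\rm ref}\|_{\mathcal Y}\leq\delta$ and $K\|\tilde h\|_{\mathcal Y}<|a|$. If $a<0$, the development disperses. If $a>0$, it contains a trapped sphere with $r\simeq a^\gamma$. In both cases $\mathcal K\simeq\varepsilon|a|^{-2\gamma}$.*

*Proof.* (a) By (4.4) and (3.2), condition (6.1) holds for all $\tau$. Proposition 6.2 gives an untrapped solution on $-1\leq u<0$, and all its outgoing cones reach $r=\infty$. At the centre, $e^\phi\simeq\varrho^{-2}\to\infty$, while the proper time is comparable to $\int\varrho\,d\tau<\infty$. So this is the maximal development. Its null infinity is incomplete by the last assertion of Proposition 6.2.

(b) We use the gauge parameter $s$ of $\pi$ for $h_0$ as well, and set $\mathbf d=\iota_sh_0-\iota_s\pi$. Fix $K$ so large that, for small $\delta$,
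$$\tfrac12\leq\ell_0(\mathbf d)/a\leq2,\qquad\|\mathbf d\|\leq C|a|\leq C\delta.$$
Arguing by contradiction, it suffices to consider sequences with $\varepsilon_n,\delta_n\to0$ and with $a_n$ of fixed sign. We must prove the assertions for large $n$, with constants independent of $n$. Lemma 8.1 applies. At times $\tau_n+O(1)$, the scale $\varrho$ is comparable to
$$\mu_n:=e^{-\alpha_{\varepsilon_n}\tau_n}\simeq|a_n|^\gamma.$$

*The case $a_n<0$.* By Lemma 5.1, we can fix $\bar\sigma$ such that
$$\max_y\hat h_-(\bar\sigma,y)+2<\log\big(b_0/(L+1)^2\big).$$
Since $\hat h_-\leq\hat h_*$, Lemma 8.1 and (3.2) give (6.1) on $[0,\tau_n+\bar\sigma]$, with $A$ independent of $n$. Proposition 6.2 extends the solution to the exterior. On the whole last cone we then have $h\leq H_b$, $|rh_r|\leq A_1$, $h\to h_\infty$ and $h\leq C-2\log\mu_n$.

By Proposition 6.3, the solution disperses and $e^\phi\leq C\mu_n^{-2}$ afterwards. At earlier times, $e^\phi\simeq\varrho^{-2}$ at the centre. Hence $\mathcal K\simeq\varepsilon_n\mu_n^{-2}$.

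*The case $a_n>0$.* Take $u^0$ as in Section 7 and set $\bar\sigma=-\log|u^0|$. We may assume that $u^0$ is so negative that (6.1) holds on $[0,\tau_n+\bar\sigma]$ for large $n$. By Proposition 6.2, these cones reach $r=\infty$. So $\mathcal K\gtrsim\varepsilon_n\mu_n^{-2}$.

Multiply $u$ and $v$ by $e^{\tau_n}$. Then rescale the metric and shift $\phi$ so that $\lambda(u^0,0)=1$. This divides lengths by a factor comparable to $\mu_n$. By Lemma 8.1, the rescaled solutions satisfy the hypotheses of Proposition 7.1. In the original variables, this gives a trapped sphere with $r\simeq\mu_n$.

In the rescaled variables, no cone with $u\geq v_1$ reaches $r=\infty$. For $u^0\leq u\leq v_1$, the field at the centre converges uniformly to $\phi_+$. Hence $\mathcal K\lesssim\varepsilon_n\mu_n^{-2}$. ∎

### 8.3. Proof of Theorem 1.2

Let $\mathcal O$ be the open ball of radius $\delta'\ll\delta$ around $h_{\rm ref}$, and let $\varepsilon\ll\delta'$. For $h_0\in\mathcal O$, Propositions 4.1 and 4.2 give
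$$\Theta_\varepsilon\big(\iota_s(h_0-ae)\big)=s\,\mathbf g_1-a\,\mathbf g+O\big(s^2+a^2+\varepsilon+\|h_0-h_{\rm ref}\|_{\mathcal Y}\big).$$
The left-hand side is continuous in $(s,a)$ and takes values in $\operatorname{span}\{\mathbf g_1,\mathbf g\}$. By Brouwer's fixed point theorem, it has a zero with
$$|s|+|a|\leq C\big(\varepsilon+\|h_0-h_{\rm ref}\|_{\mathcal Y}\big).$$
Thus $h_0-ae\in\mathcal M_\delta$.

Suppose that also $h_0'-a'e\in\mathcal M_\delta$. The three outcomes in Definition 1.1 exclude one another, so Proposition 8.2 forces
$$|a-a'|\leq K\|h_0-h_0'\|_{\mathcal Y}.$$
Hence $\Gamma(h_0):=a$ is well defined and Lipschitz, and $\Gamma(\cdot+a''e)=\Gamma+a''$ within $\mathcal O$. Since $|\Gamma(h_{\rm ref})|\leq C\varepsilon$, the zero set of $\Gamma$ meets $\mathcal O$.

Assertions 1–3 and (1.2) follow from Proposition 8.2 with $\pi=h_0-\Gamma(h_0)e$ and $\tilde h=0$. Returning from $\phi$ to $\varphi$ and to the original unit of length changes only constants that depend on $p$ and $\chi$. We finally replace $\mathcal O$ by a ball in the original variables, centred at a point of the threshold. ∎
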